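\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title[Non-integrable Benjamin--Ono equations]{Global decay and soliton formation for non-integrable Benjamin--Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which small, smooth and localized solutions of
\begin{equation*}
\partial_tu=\partial_x\big(|D|u-u^2-g(u)\big),\qquad g(u)=\beta u^3+O(u^4),
\end{equation*}
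obey the linear decay bound for all time. Here $g$ is any smooth real function with this expansion. The answer depends on the sign of one number $a$, which equals $\int u\,dx$ up to a quadratic error. If $a\leq0$, the solution is global, decays like $t^{-1/2}$, and exhibits modified scattering. If $a>0$, a soliton of speed $e^{-2\pi/a}$ forms at times of order $e^{4\pi/a}$. Both behaviors come from an explicit logarithmic correction to the amplitude of the long waves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the long-time behavior of small real solutions of the generalized Benjamin--Ono equation
\begin{equation}\label{eq}
\partial_tu=\partial_x\big(|D|u-u^2-g(u)\big),\qquad u(0)=u_0,\qquad D=-i\partial_x,
\end{equation}
where $x\in\R$, $g\in C^\infty(\R:\R)$, and $g(z)=\beta z^3+O(z^4)$ near $z=0$. After a change of frame and a multiplication of $u$ by a constant, \eqref{eq} covers every smooth flux whose second derivative does not vanish at the origin. The case $g=0$ is the integrable Benjamin--Ono equation, which has the solitons
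\begin{equation*}
R_c(x-ct),\qquad R_c(x):=\frac{2c}{1+c^2x^2},\qquad c>0.
\end{equation*}

We ask which small localized solutions of \eqref{eq} decay like linear waves for all time. To state the answer, let
\begin{equation}\label{Phi}
\Phi(s):=-e^{-is^2/4}\int_s^\infty e^{iz^2/4}\,dz,
\end{equation}
and let $\Psi$ be the primitive of $\Phi$ such that $\Psi(s)+2i\log s\to0$ as $s\to+\infty$. For $a\in\R$ we set
\begin{equation}\label{Qa}
\DD_a(t,s):=4\pi-a\log t+ia\Psi(s),\qquad Q_a(t,s):=-\frac{a\,\Phi(s)}{\DD_a(t,s)}.
\end{equation}

\begin{theo}\label{main}
There is $\ov\eps>0$, depending only on $g$, with the following property. Let $u_0$ be real, with
\begin{equation}\label{data}
0<\|u_0\|_{H^{100}}+\|xu_0\|_{L^2}=\eps_0\leq\ov\eps,\qquad M:=\int_\R u_0\,dx,
\end{equation}
and let $p_1:=1/250$. Then there is a real number $a$, with $|a-M|\lesssim\eps_0^2$, such that the following statements hold for the solution $u$ of \eqref{eq}.

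(i) If $a\leq0$, then $u\in C([0,\infty):H^{100})$ and
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}+\|\partial_xu(t)\|_{L^\infty}\lesssim\eps_0(1+t)^{-1/2}\qquad\text{for all }t\geq0.
\end{equation}
There is a function $W$, with $W(v)=0$ for $v>0$ and $(1+|v|)|W(v)|\lesssim\eps_0$, such that
\begin{equation}\label{modscat}
u(t,x)=\frac{2}{\sqrt t}\Re\Big[W\Big(\frac xt\Big)\exp\Big(-\frac{ix^2}{4t}+\frac{3i\beta}{2}\,\frac xt\,\Big|W\Big(\frac xt\Big)\Big|^2\log t\Big)\Big]+O(\eps_0t^{-1/2-p_1})
\end{equation}
for $t\geq1$ and $|x|\geq t^{49/50}$. Moreover
\begin{equation}\label{trace}
\|u_0\|_{L^2}^2=2\int_{-\infty}^0|W(v)|^2\,dv,\qquad M=-2\int_{-\infty}^0|W(v)|^2\,\frac{dv}{|v|}.
\end{equation}

(ii) If $a>0$, let $c:=e^{-2\pi/a}$ and $T_*:=\eps_0^{-1/2}c^{-2}$. Then $u\in C([0,T_*]:H^{100})$ and
\begin{equation}\label{soliton}
\|u(t)-R_c(\cdot-ct)\|_{L^\infty}\lesssim t^{-1/2}\qquad\text{for }1\leq t\leq T_*.
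\end{equation}
In particular $\|u(T_*)\|_{L^\infty}\geq\eps_0^{-1/4}T_*^{-1/2}$, so \eqref{decay} fails.

(iii) In both cases, for $t\geq1$ (and $t\leq T_*$ if $a>0$) and $|x|\leq t^{49/50}$,
\begin{equation}\label{front}
u(t,x)=\frac2{\sqrt t}\Re Q_a\Big(t,\frac x{\sqrt t}\Big)+O(\eps_0t^{-1/2-p_1}).
\end{equation}

Case (i) occurs whenever $M\leq-C\eps_0^2$, for a suitable constant $C$. Case (ii) occurs whenever $M\geq0$.
\end{theo}

{\bf Remark:} The theorem contains two logarithmic corrections. The phase in \eqref{modscat} comes from the cubic term. The term $a\log t$ in \eqref{Qa} comes from the quadratic term and acts on the amplitude. This second correction is what allows us to go past the almost global time scale $e^{\mathrm{const}/\eps_0}$. When $a<0$ it improves the decay: in the region $|x|\lesssim\sqrt t$, the leading term of $u$ is $2\Re\Phi(x/\sqrt t)/(\sqrt t\log t)$, independently of $u_0$ and $g$.

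In case (ii) we follow the solution until the soliton is much larger than the radiation and well separated from it. We do not prove that it persists after time $T_*$. The number of derivatives in \eqref{data} is not optimized.

\subsection{Previous results on the decay of small solutions}

If the quadratic term is absent, the problem is of the usual long-range type. Hayashi and Naumkin \cite{HNBO} proved decay for Benjamin--Ono equations with power nonlinearities of degree at least three, with modified scattering in the cubic case. The quadratic term is stronger, since it is critical at zero frequency.

For $g=0$, Ifrim and Tataru \cite{ITBO} proved the bound $|u|\lesssim\eps_0t^{-1/2}$ up to times $e^{\mathrm{const}/\eps_0}$, assuming only that $u_0$ and $xu_0$ are small in $L^2$. They conjectured that such a solution is either dispersive for all time or resolves into a soliton and a dispersive part. An analogous finite-time result for KdV is in \cite{IKT}.

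More is now known when $g=0$, by integrable methods. Exponentially small eigenvalues of the Lax operator, logarithmic singularities of the scattering data, and trace formulas like \eqref{trace} appear in \cite{KM,PS}. Using the explicit formula of G\'erard \cite{Ge}, Gassot, G\'erard and Miller proved soliton resolution for regular decaying data \cite{GGM2}. For a class of rational data they also found the enhanced decay and a universal profile in the region $x=O(\sqrt t)$ \cite{GGM1}. We claim no priority for these phenomena in the integrable case.

The explicit formula is not available when $g\neq0$. The term $\beta u^3$ is also not a short-range perturbation, like those of the cubic Schr\"odinger equation treated by Deift and Zhou \cite{DZ}. To our knowledge, Theorem \ref{main} is the first result giving global dispersive decay, or the formation of a soliton from small localized data, for a non-integrable equation of the form \eqref{eq}.

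\subsection{Motivation: a logarithmic correction at zero frequency}

The Benjamin--Ono equation describes long internal waves in a deep fluid \cite{Be,On}. It arises by truncating an expansion, so one would like to know whether its long-time dynamics survive when higher powers of $u$ are kept.

Our starting point is the work of Ionescu and Pusateri \cite{IP} on a cubic fractional Schr\"odinger equation, which builds on \cite{HN,KP}. Their idea is to let the Sobolev and weighted norms grow slowly, and to recover sharp decay from an ordinary differential equation in $\log t$ for the profile. Finding the correct logarithmic term is what turns an almost global bound into a global one.

For \eqref{eq} we need this idea twice. Along a ray $x=vt$ with $v\neq0$, the equation for the profile only rotates its phase. At $v=0$ the relevant quantity is different. The outgoing waves create a mean flow that carries part of the conserved mass $M$. What remains for the waves of speed less than $v_0$ is, heuristically,
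\begin{equation*}
\mathcal A(v_0)=M+2\int_{-\infty}^0\frac{|W(v)|^2}{v_0-v}\,dv.
\end{equation*}
The slow waves have amplitude proportional to $\mathcal A$, and this leads to the Riccati equation $v_0\mathcal A'=-\mathcal A^2/(2\pi)$. Its solutions are $\mathcal A=a/(1+\frac a{2\pi}\log v_0)$. If $a\leq0$ they stay small as $v_0\to0$. If $a>0$ they have a pole at $v_0=e^{-2\pi/a}$, which is the speed of the soliton.

Several tools are borrowed. We build our energies from the Lax pair of the unperturbed equation \cite{Na,BK}, in the form used in \cite{Ge,KLV}. For $g=0$, the conservation of our weighted norm is the identity found in \cite{ITBO}. The averaging in Lemma \ref{rays} is a form of testing by wave packets \cite{ITwp}; see also \cite{LS}. The exponential substitution in Lemma \ref{frontlem} is close to Tao's gauge transformation \cite{Ta}. The main additional ingredients are the identity \eqref{ode2}, which leads to a linear system for the long waves, and a quartic correction to the weighted energy.

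\vskip10pt
In section \ref{sec2} we derive Theorem \ref{main} from the local theory (Proposition \ref{local}), a bootstrap estimate (Proposition \ref{boot}), and bounds on the function $Q_a$ (Lemma \ref{profile}). Lemma \ref{profile} is proved in section \ref{sec3}. In section \ref{sec4} we reduce Proposition \ref{boot} to two lemmas and prove the first, which contains the energy estimates. The second, which contains the asymptotic analysis, is proved in section \ref{sec5}.

\section{Proof of Theorem \ref{main}}\label{sec2}

We fix
\begin{equation*}
k:=100,\qquad\sigma:=1/50,\qquad\delta:=10^{-5},\qquad t_0:=2^{30},\qquad\eps_1:=K\eps_0.
\end{equation*}
The large constant $K$ is chosen first and $\ov\eps$ afterwards, so that in particular $\eps_1^2\leq\eps_0$. Implicit constants may depend on $g$, but not on $K$ until $K$ has been fixed. Note that $p_1=\sigma/5$. We write $\langle z\rangle=(1+z^2)^{1/2}$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$.

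Let $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$, and let $\Pi$ be the projection onto the space $L^2_+$ of functions with positive frequencies:
\begin{equation}\label{Pi}
\Pi f(x)=\frac12f(x)+\frac i{2\pi}\,\mathrm{p.v.}\!\int\frac{f(x')}{x-x'}\,dx'.
\end{equation}
Given a solution $u$ we define
\begin{equation}\label{defs}
\begin{gathered}
q:=\Pi u,\qquad\rho:=|q|^2,\qquad N:=\frac{iM}{2\pi}+2t\,\Pi\rho,\\
A(t):=2\pi\Im N(t,t^{1-\sigma}),\qquad\tau(t):=\frac\sigma{2\pi}\log t.
\end{gathered}
\end{equation}
Thus $u=q+\ov q$ and $N+\ov N=2t\rho$. We begin with the local theory.

\begin{pro}\label{local}
(i) If $u_0\in H^k$ and $xu_0\in L^2$, then \eqref{eq} has a unique local solution with $u\in C_tH^k$ and $xu\in C_tL^2$. It can be continued as long as $\|u\|_{H^k}$ is bounded, and it depends continuously on the data in $H^k$. If $u_0,xu_0\in H^\infty$, then $u,xu\in C_tH^\infty$. The quantities $\|u\|_2$ and $\int u\,dx$ are conserved.

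(ii) Under \eqref{data}, the solution exists on $[0,t_0]$, and $\|u\|_{H^k}+\|xu\|_2\lesssim\eps_0$ there.
\end{pro}

\begin{proof}
This is the classical energy method; see \cite{Io,ABFS}. With $f(u)=u^2+g(u)$, it rests on the inequality $\frac d{dt}\|u\|_{H^k}\leq C(\|u\|_\infty)\|u\|_{W^{1,\infty}}\|u\|_{H^k}$ and on the linear equation
\begin{equation*}
\partial_t(xu)=\partial_x|D|(xu)-f'(u)\partial_x(xu)-2|D|u+uf'(u).
\end{equation*}
These also give (ii), because $\eps_0t_0$ is small.
\end{proof}

The central estimate is the following.

\begin{pro}\label{boot}
Assume \eqref{data}, and let $u$ be a solution on $[0,T]$, $T\geq t_0$. Assume that, for $t\in[t_0,T]$,
\begin{equation}\label{B1}
\|q(t)\|_{W^{1,\infty}}\leq\eps_1t^{-1/2+\delta},\qquad\int_{t_0}^t\|q(t')\|_{W^{1,\infty}}^2\,dt'\leq\eps_0^{1/4}\log t,
\end{equation}
and that there are real numbers $b(t)$ such that
\begin{equation}\label{B2}
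A(t)=\frac{b(t)}{1-\tau(t)b(t)},\qquad|b(t)|\leq\eps_1,\qquad b(t)\log(\eps_0^{1/2}t)\leq4\pi.
\end{equation}
Then the following hold for $t_0\leq t\leq t'\leq T$.

(i) $\|u(t)\|_{H^k}\lesssim\eps_0t^\delta$.

(ii) We have
\begin{equation}\label{bconv}
|b(t)-M|\lesssim\eps_1^2,\qquad|b(t')-b(t)|\lesssim\eps_1^2t^{-\sigma/4},
\end{equation}
\begin{equation}\label{qfront}
\big|\sqrt t\,q(t,x)-Q_{b(T)}(t,x/\sqrt t)\big|\lesssim\eps_0t^{-p_1}\qquad\text{if }|x|\leq t^{1-\sigma}.
\end{equation}

(iii) If $|x|\geq t^{1-\sigma}$, then $|q|+|q_x|\lesssim\eps_0t^{-1/2}$. If $|x|\leq t^{1-\sigma}$, then $|q_x|\lesssim|q|+\eps_0t^{-1/2}$.

(iv) If the assumptions hold for every $T$, then there is a function $W$ as in Theorem \ref{main} (i), satisfying \eqref{modscat} and \eqref{trace}.
\end{pro}

For small $\eps_0$, the assumption \eqref{B2} implies
\begin{equation}\label{B2c}
b\log t\leq5\pi,\qquad\tau b\leq\tfrac1{20},\qquad|A|\leq2\eps_1,\qquad1+\tau A=(1-\tau b)^{-1}.
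\end{equation}
Finally, we need bounds on the explicit profile.

\begin{lem}\label{profile}
Let $|a|$ be sufficiently small, $t\geq1$, and $|s|\leq\sqrt t$.

(i) The function $\Phi$ is bounded, $\Psi(s)=O(1+\log\langle s\rangle)$, and
\begin{equation}\label{ReD}
\Re\DD_a(t,s)=4\pi+2a\log\big(\langle s\rangle/\sqrt t\big)+O(|a|).
\end{equation}
If $a\log t\leq2\pi$, then $|\DD_a|\geq1$ and $|Q_a|\lesssim|a|$.

(ii) If $a>0$ and $s_*:=e^{-2\pi/a}\sqrt t$, then
\begin{equation}\label{Qbd}
|\DD_a|\gtrsim a\min(1,s_*^{-2}),\qquad|Q_a|\lesssim s_*+\frac1{1+|\log s_*|},\qquad\Big|Q_a-\frac i{s-s_*+i/s_*}\Big|\lesssim1.
\end{equation}
\end{lem}

We now show how these three results imply the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{local} and Sobolev embedding, $A(t_0)=M+O(\eps_0^2)$, and \eqref{B1}--\eqref{B2} hold for $T=t_0$ if $K$ is large.

Suppose they hold on $[t_0,T]$, and let $a=b(T)$. By \eqref{bconv}, $|b(t)|\lesssim\eps_0$. Proposition \ref{boot} (ii), (iii) and Lemma \ref{profile} give
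\begin{equation}\label{improved}
\sqrt t\,\|q(t)\|_{W^{1,\infty}}\lesssim
\begin{cases}
\eps_0&\text{if }a\log t\leq2\pi,\\
\eps_0+s_*+(1+|\log s_*|)^{-1}&\text{if }a\log t>2\pi.
\end{cases}
\end{equation}
In the second case $\log t\gtrsim1/\eps_0$, and $s_*\leq\eps_0^{-1/4}$ by \eqref{B2} at time $T$. Hence the right-hand side of \eqref{improved} is always $O(\eps_0t^\delta)$. Since $dt/t=2\,ds_*/s_*$, we also get
\begin{equation*}
\int_{t_0}^t\|q\|_{W^{1,\infty}}^2\,dt'\lesssim\eps_0^2\log t+\eps_0^{-1/2}\mathbf 1_{\{a\log t>2\pi\}}\lesssim\eps_0^{1/2}\log t.
\end{equation*}
We now fix $K$ so large that both inequalities in \eqref{B1}, and the bound $|b|\leq\eps_1$, are improved by a factor $2$.

Let $T_*$ be the supremum of the times $T$ for which \eqref{B1}--\eqref{B2} hold on $[t_0,T]$.

Assume first that $T_*=\infty$. By \eqref{bconv}, $a:=\lim_{t\to\infty}b(t)$ exists and $|a-M|\lesssim\eps_0^2$. The last inequality in \eqref{B2} gives $a\leq0$. Letting $T\to\infty$ in \eqref{improved} and \eqref{qfront}, we obtain \eqref{decay} and \eqref{front}. The rest of part (i) is Proposition \ref{boot} (iv).

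Assume now that $T_*<\infty$. By Proposition \ref{boot} (i), the solution continues past $T_*$. By \eqref{B2c}, $1+\tau A$ is bounded below on $[t_0,T_*)$, so $b=A/(1+\tau A)$ is continuous near $T_*$. The assumptions therefore hold at $T_*$, and the only one that can be an equality is $b(T_*)\log(\eps_0^{1/2}T_*)\leq4\pi$. Since $|b(T_*)|\lesssim\eps_0$, equality forces $a:=b(T_*)>0$ and $T_*=\eps_0^{-1/2}e^{4\pi/a}$. Again \eqref{front} follows from \eqref{qfront}. With $s=x/\sqrt t$ and $s_*=c\sqrt t$ we have
\begin{equation*}
R_c(x-ct)=\frac2{\sqrt t}\Re\frac i{s-s_*+i/s_*}.
\end{equation*}
So \eqref{soliton} follows from \eqref{qfront} and \eqref{Qbd} when $|x|\leq t^{1-\sigma}$. When $|x|\geq t^{1-\sigma}$, we have $|u|\lesssim\eps_0t^{-1/2}$, and also $R_c(x-ct)\lesssim t^{-1/2}$. Indeed, either $s_*\leq1$, or $t\geq e^{4\pi/a}$ and $|s|\geq2\eps_0^{-1/4}\geq2s_*$. At $t=T_*$ the soliton has height $2c=2\eps_0^{-1/4}T_*^{-1/2}$, which gives the lower bound in part (ii).

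For $t\leq t_0$ all the estimates follow from Proposition \ref{local} (ii). Finally, if $a\leq0$, then \eqref{trace} and $u_0\neq0$ give $M<0$. Together with $|a-M|\lesssim\eps_0^2$, this proves the last two assertions of the theorem.
\end{proof}

\section{Proof of Lemma \ref{profile}}\label{sec3}

By \eqref{Phi} we have $\Phi'+\frac i2s\Phi=1$. Integration by parts gives
\begin{equation}\label{asy}
\begin{aligned}
&\Phi(s)=-\frac{2i}s-\frac4{s^3}+O(s^{-5}),\qquad i\Psi(s)=2\log s+\frac{2i}{s^2}+O(s^{-4}),&&s\geq1,\\
&\Phi(s)=-2\sqrt\pi\,e^{i\pi/4}e^{-is^2/4}-\frac{2i}s+O(|s|^{-3}),&&s\leq-1.
\end{aligned}
\end{equation}
Hence $-\Im\Psi=2\log\langle s\rangle+O(1)$ on $\R$. Since $(|\Phi|^2)'=2\Re\Phi$, we also have $\Re\Psi=\frac12|\Phi|^2$. This proves \eqref{ReD}. If $a\log t\leq2\pi$ and $|s|\leq\sqrt t$, then \eqref{ReD} gives $\Re\DD_a\geq2\pi-O(|a|)$, and part (i) follows.

Next we check that $\Phi$ has no real zeros. For $s\geq0$,
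\begin{equation*}
-\Im\Phi(s)=\int_0^\infty\frac{\sin(\omega/4)}{2\sqrt{\omega+s^2}}\,d\omega>0,
\end{equation*}
because the factor multiplying the sine decreases. For $s<0$, the same reason gives $\int_0^{|s|}\sin(z^2/4)\,dz\geq0$, so $\Im\int_s^\infty e^{iz^2/4}dz>0$. With \eqref{asy}, this shows that $|\Phi(s)|\approx\langle\max(s,0)\rangle^{-1}$.

Let now $a>0$ and $d:=\DD_a/a=-2\log s_*+i\Psi$. Then $Q_a=-\Phi/d$ and
\begin{equation*}
\Re d=2\log(\langle s\rangle/s_*)+O(1),\qquad\Im d=\tfrac12|\Phi|^2.
\end{equation*}
If $\langle s\rangle\geq Cs_*$, with $C$ large, then $|d|\gtrsim\max(1,\log(1/s_*))$. Otherwise $s_*\gtrsim1$, $|d|\gtrsim s_*^{-2}$, and $|Q_a|\leq2/|\Phi|\lesssim s_*$. This proves the first two bounds in \eqref{Qbd}.

For the third, let $Z:=s-s_*+i/s_*$, so that $|Z|\geq1/s_*$. If $s_*$ is bounded, both $Q_a$ and $i/Z$ are bounded. Assume therefore that $s_*$ is large. If $s\notin[s_*/2,2s_*]$, then $|Z|\gtrsim1$. In that case $|Q_a|\lesssim1$ as well: we use $|Q_a|\leq2/|\Phi|$ if $s$ is bounded above, and $|\Re d|\geq1$, which follows from \eqref{asy}, if $s$ is large. If $s\in[s_*/2,2s_*]$, then \eqref{asy} gives
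\begin{equation*}
|d|\gtrsim\frac{|Z|}{s_*},\qquad d=\frac{2Z}{s_*}+O\Big(\frac{|Z|^2}{s_*^2}\Big),\qquad-\Phi=\frac{2i}{s_*}+O\Big(\frac{|Z|}{s_*^2}\Big).
\end{equation*}
Therefore $Q_a-i/Z=(-\Phi Z-id)/(Zd)=O(1/s_*)$. \qed

\section{Proof of Proposition \ref{boot}}\label{sec4}

We first collect the algebraic identities. On $L^2_+$ let $T_f\psi:=\Pi(f\psi)$, and
\begin{equation*}
L:=D-T_u,\qquad P:=-i\partial_x^2-2T_u\partial_x-2T_{\ov q_x}.
\end{equation*}
Define $X$ by $\widehat{X\psi}=i\partial_\xi\widehat\psi$ on $(0,\infty)$. Then $x\psi=X\psi+\frac i{2\pi}\widehat\psi(0+)$, and $X\Pi f=\Pi(xf)$ if $f,xf\in L^2$. We write $g$ for $g(u)$, and set $G:=\Pi g$. Since $\Pi(u^2)=q^2+2\Pi\rho$, equation \eqref{eq} becomes
\begin{equation}\label{qeq}
q_t=Pq-G_x=-iq_{xx}+F,\qquad F:=-2qq_x-t^{-1}N_x-G_x.
\end{equation}
We also have
\begin{equation}\label{lax}
\Re\langle P\psi,\psi\rangle=0,\qquad\partial_tL=[P,L]+T_{g_x},\qquad[X,P]=-2L.
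\end{equation}
The first identity follows from $u_x=2\Re q_x$. For the second, a direct expansion gives
\begin{equation*}
[P,L]=iT_{q_{xx}-\ov q_{xx}}+2\big(T_uT_{q_x}+T_{\ov q_x}T_u\big)=-T_{\partial_x|D|u}+2T_{uu_x}.
\end{equation*}
For the third, we use $[X,\partial_x]=-1$ and $[X,T_f]\psi=\frac i{2\pi}\widehat\psi(0+)\Pi f$, together with $\Pi\ov q_x=0$ and $\widehat{\psi_x}(0+)=0$.

Our weighted quantity is
\begin{equation*}
y:=(X+2tL)q\in L^2_+.
\end{equation*}
Since $\widehat q(0+)=M$ and $\Pi(uq)=q^2+\Pi\rho$, this definition can be rewritten as
\begin{equation}\label{ode1}
xq-2itq_x=h:=h_0+y,\qquad h_0:=N+2tq^2.
\end{equation}
Equivalently,
\begin{equation}\label{Edef}
q_x=-\frac{ix}{2t}\,q+E,\qquad E:=\frac{ih}{2t}.
\end{equation}
It follows that $\rho_x=2\Re(\ov qE)$. Using $2t\rho=N+\ov N$, we compute
\begin{equation*}
2t\rho_x=i\ov qh-iq\ov h=iNq-i\ov N\ov q+i(\ov qy-q\ov y).
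\end{equation*}
The function $Nq$ belongs to $L^2_+$. Applying $\Pi$, we obtain the key identity
\begin{equation}\label{ode2}
N_x=iNq+r,\qquad r:=i\Pi(\ov qy-q\ov y).
\end{equation}
Up to terms that involve $y$, \eqref{ode1} and \eqref{ode2} form a closed system of ordinary differential equations in $x$ for the pair $(q,N)$. Finally, \eqref{qeq} and \eqref{ode1} give
\begin{equation}\label{scal}
(2t\partial_t+x\partial_x+1)q=\partial_x(y-N-2tG).
\end{equation}

Proposition \ref{boot} is the combination of the next two lemmas.

\begin{lem}\label{energy}
If \eqref{B1} holds on $[t_0,T]$, then, on this interval,
\begin{equation}\label{en}
t^{-\delta}\|u(t)\|_{H^k}+t^{-10\delta}\|y(t)\|_2\lesssim\eps_0.
\end{equation}
\end{lem}

\begin{lem}\label{asymp}
If \eqref{B1}, \eqref{B2} and \eqref{en} hold on $[t_0,T]$, then parts (ii), (iii) and (iv) of Proposition \ref{boot} hold.
\end{lem}

Both proofs use the commutator estimate
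\begin{equation}\label{comm}
\|\Pi(\ov f_x\psi)\|_2+\|\partial_x\Pi(\ov f\psi)\|_2\lesssim\|f\|_\infty\|\psi_x\|_2,\qquad f\in L^2_+\cap W^{1,\infty},\quad\psi\in H^1.
\end{equation}
It suffices to bound the first term. The frequencies $\eta_1$ of $\ov f$ and $\eta_2$ of $\psi$ that contribute to it satisfy $|\eta_1|\leq\eta_2$. So it is $\Pi$ applied to the bilinear multiplier with symbol $(\eta_1/\eta_2)\chi_0(\eta_1/\eta_2)$, acting on $(\ov f,\psi_x)$, where $\chi_0\in C_c^\infty$ equals $1$ on $[-1,1]$. By the Coifman--Meyer theorem \cite{CM}, a symbol that is homogeneous of degree $0$ and smooth away from the origin defines a bounded map $L^\infty\times L^2\to L^2$. This proves \eqref{comm}.

Both proofs also use the following bounds.

\begin{lem}\label{basic}
Assume \eqref{B1}, and assume that the left-hand side of \eqref{en} is at most $\eps_2$, where $\eps_0\leq\eps_2\leq\eps_1$. Let $G_1:=G-\beta q^3-3\beta\rho q$. Then, for every interval $I$ of length one,
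\begin{gather}
\|N\|_\infty+\|h_0\|_\infty\lesssim\eps_0t^{3\delta},\qquad\|r\|_2\lesssim\eps_1^2t^{-1/2+11\delta},\label{b1}\\
\|qE\|_2+\|\rho_x\|_2+t^{-1}\|N_x\|_2+\|G_x\|_2\lesssim\eps_1^2t^{-1+3\delta},\label{b2}\\
\|E\|_{L^2(I)}\lesssim\eps_2t^{-1+10\delta},\qquad|E(t,x)|\lesssim\eps_2\langle x/t\rangle t^{-2/3},\label{b3}\\
\|\partial_xG_1\|_2\lesssim\eps_1^3t^{-3/2+4\delta}.\label{b4}
\end{gather}
\end{lem}

\begin{proof}
Splitting the integral in \eqref{Pi} at $|x-x'|=1/t$ and $|x-x'|=t$ gives
\begin{equation*}
\|\Pi\rho\|_\infty\lesssim\|\rho\|_\infty\log t+t^{-1}(\|\rho\|_1+\|\rho_x\|_\infty)\lesssim\eps_1^2t^{-1+3\delta}.
\end{equation*}
Since $|M|\lesssim\eps_0$ and $\|r\|_2\lesssim\|q\|_\infty\|y\|_2$, this proves \eqref{b1}. For \eqref{b2} we use
\begin{equation*}
t\|qE\|_2\leq\|q\|_2\|h_0\|_\infty+\|q\|_\infty\|y\|_2,\qquad\|q\|_2\leq\eps_0,\qquad\|G_x\|_2\lesssim\|u\|_\infty^2\|u_x\|_2.
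\end{equation*}
The first bound in \eqref{b3} follows from \eqref{b1}. By \eqref{Edef}, $\|E\|_{H^2(I)}\lesssim\eps_2\langle x/t\rangle t^\delta$ for $x\in I$. The second bound then follows from $\|E\|_{L^\infty(I)}\lesssim\|E\|_{L^2(I)}^{3/4}\|E\|_{H^2(I)}^{1/4}$. Finally,
\begin{equation*}
G_1=3\beta\big[\Pi(\rho\ov q)-\ov{\Pi(\rho\ov q)}\big]+\Pi\big(g(u)-\beta u^3\big).
\end{equation*}
So \eqref{comm} gives $\|\partial_xG_1\|_2\lesssim\|q\|_\infty\|\rho_x\|_2+\|u\|_\infty^3\|u_x\|_2$, which is \eqref{b4}.
\end{proof}

\subsection{Proof of Lemma \ref{energy}}
We may assume that $u_0,xu_0\in H^\infty$. Indeed, solutions with approximating data satisfy \eqref{B1} up to a harmless factor $2$, and \eqref{en} passes to the limit by lower semicontinuity. The bound \eqref{en} holds at $t=t_0$. By continuity, we may assume in proving it that its left-hand side is at most $\eps_1$. Then Lemma \ref{basic} applies with $\eps_2=\eps_1$.

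{\bf Step 1.} We estimate the Sobolev norm. By the Gagliardo--Nirenberg inequality,
\begin{equation*}
\kappa:=\|q\|_{W^{k-1,\infty}}\lesssim\|q\|_\infty^{1/199}\|q\|_{H^k}^{198/199}\lesssim\eps_1t^{-2\delta}.
\end{equation*}
The operator $T_u$ has norm $O(\kappa)$ on $H^m$ for $m\leq k-1$. Hence
\begin{equation}\label{LD}
\|(L^j-D^j)\psi\|_{H^m}\lesssim\kappa\|\psi\|_{H^{m+j-1}},\qquad j\geq1,\quad m+j\leq k.
\end{equation}
Writing $L^kq-D^kq=(L^{k-1}-D^{k-1})Lq-D^{k-1}\Pi(uq)$, we get
\begin{equation}\label{LDk}
\|L^kq-D^kq\|_{H^1}\lesssim\kappa\|u\|_{H^k}.
\end{equation}
In particular $\|L^kq\|_2+\|q\|_2\approx\|u\|_{H^k}$. By \eqref{qeq} and \eqref{lax},
\begin{equation*}
(\partial_t-P)L^kq=-L^kG_x+\sum_{j=0}^{k-1}L^jT_{g_x}L^{k-1-j}q.
\end{equation*}
Moser's inequality gives $\|g\|_{H^k}\lesssim\|u\|_\infty^2\|u\|_{H^k}$. By \eqref{LD} and Sobolev embedding,
\begin{equation*}
\|L^{k-1-j}q\|_{W^{j,\infty}}\lesssim\kappa+\kappa\|u\|_{H^k}\lesssim1.
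\end{equation*}
So the sum, and also $(L^k-D^k)G_x$, have $L^2$ norm $O(\|g\|_{H^k})$. By \eqref{LDk} and one integration by parts,
\begin{equation*}
\Re\langle D^kG_x,L^kq\rangle=\frac12\int\partial_x^{k+1}g(u)\,\partial_x^ku\,dx+O\big(\|g\|_{H^k}\|u\|_{H^k}\big).
\end{equation*}
The integral is $O(\|u\|_{W^{1,\infty}}^2\|u\|_{H^k}^2)$, by the usual commutator estimate for $[\partial_x^k,g'(u)]u_x$ and an integration by parts. Therefore
\begin{equation*}
\frac d{dt}\big(\|L^kq\|_2^2+\|q\|_2^2\big)\lesssim\|q\|_{W^{1,\infty}}^2\|u\|_{H^k}^2.
\end{equation*}
Gronwall's inequality and \eqref{B1} give $\|u\|_{H^k}\lesssim\eps_0t^\delta$.

{\bf Step 2.} We derive an equation for $w:=y-2tG$. In this step and the next, $v:=x/t$, and $\mathcal R$ denotes any function such that
\begin{equation*}
\|\mathcal R\|_2\lesssim\eps_1^3t^{-1+6\delta}.
\end{equation*}
By \eqref{qeq} and \eqref{lax}, $y_t-Py=-(X+2tL)G_x+2t\Pi(g_xq)$. We also have
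\begin{equation*}
PG-LG_x=-\Pi(uG_x+2\ov q_xG),\qquad XG_x+2tG_t=\Pi\big[g'(u)(xu_x+2tu_t)\big].
\end{equation*}
By \eqref{scal}, $xu_x+2tu_t=(w+\ov w)_x-2t\rho_x-u$. Combining these formulas,
\begin{equation}\label{weq}
w_t-Pw=-\Pi\big[g'(u)(w+\ov w)_x\big]+\Pi\big[ug'(u)-2g+2tg'(u)\rho_x\big]+2tB(G),
\end{equation}
where
\begin{equation*}
B(\psi):=\Pi\big(q\ov\psi_x-\ov q\psi_x-2\ov q_x\psi\big).
\end{equation*}
The second term on the right of \eqref{weq} is of type $\mathcal R$, by \eqref{B1} and \eqref{b2}. By \eqref{comm}, $\|B(\psi)\|_2\lesssim\|q\|_\infty\|\psi_x\|_2$, so $tB(G_1)=\mathcal R$ by \eqref{b4}. For the other two parts of $G$ we compute
\begin{equation*}
B(\rho q)=-\Pi(\rho\rho_x),\qquad B(q^3)=\Pi\big[\tfrac32\rho\,(\ov q^2)_x-2q^2\rho_x-\rho qq_x\big].
\end{equation*}
By \eqref{comm} and \eqref{b2}, all of these terms except $\rho qq_x$ are of type $\mathcal R$ after multiplication by $t$. In the remaining term we use \eqref{Edef} and $t\rho qE=\mathcal R$. The result is
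\begin{equation}\label{weq2}
w_t-Pw=-\Pi\big[g'(u)(w+\ov w)_x\big]+i\beta t\,\Pi(v\ov qq^3)+\mathcal R.
\end{equation}

{\bf Step 3.} The quartic term in \eqref{weq2} decays only like $t^{-1/2}$ in $L^2$, but it oscillates. We remove it with the correction
\begin{equation*}
\Theta:=2\beta t\alpha\,\ov qq^3,\qquad\alpha:=\frac t{x+i\sqrt t}.
\end{equation*}
Let $\LL:=\partial_t+i\partial_x^2$. The function $\alpha$ satisfies
\begin{equation*}
|\alpha|\leq\sqrt t,\qquad|v\alpha|\leq1,\qquad\|\alpha\|_2\lesssim t^{3/4},\qquad t\alpha_x=-\alpha^2,\qquad|\LL(t\alpha)|\lesssim|\alpha|.
\end{equation*}
From \eqref{Edef} and Lemma \ref{basic} we obtain
\begin{equation}\label{al}
\begin{gathered}
\|\alpha E\|_2\lesssim\eps_1t^{-1/4+3\delta},\qquad\|\alpha q_x\|_2\lesssim\eps_1,\qquad\|\alpha E\|_\infty+\|\alpha q_x\|_\infty\lesssim\eps_1t^{-1/6},\\
\|\alpha E^2\|_2\lesssim t^{-1}\big(\|\alpha E\|_2\|h_0\|_\infty+\|\alpha E\|_\infty\|y\|_2\big)\lesssim\eps_1^2t^{-9/8}.
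\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{Th}
\|\Theta\|_2\lesssim\eps_1^4,\qquad\|\Theta_x\|_2\lesssim\eps_1^4t^{-1/2+3\delta},\qquad\|(\alpha q^3)_x\|_\infty\lesssim\eps_1^3t^{-9/8}.
\end{equation}

We claim that
\begin{equation}\label{LTh}
\LL\Theta=-i\beta tv\,\ov qq^3+2\beta\alpha q^3\ov w_x+\mathcal R.
\end{equation}
The terms in which a derivative falls on $t\alpha$ are bounded pointwise by $|\alpha||q|^4+\sqrt t\,|q|^3|\alpha E|$, so they are of type $\mathcal R$. Next, $\LL q=F$ and $\LL\ov q=\ov F+2i\ov q_{xx}$. Hence
\begin{equation*}
\LL(\ov qq^3)=q^3\ov F+3\rho qF+6iqq_x\rho_x+2iq^3\ov q_{xx},
\end{equation*}
and, differentiating \eqref{Edef},
\begin{equation*}
2iq^3\ov q_{xx}=-\tfrac i2v^2\ov qq^3-vq^3\ov E-t^{-1}\ov qq^3+t^{-1}q^3\ov h_x.
\end{equation*}
We multiply these terms by $t\alpha$ and estimate them in turn.

Since $h_x-w_x=N_x+4tqq_x+2tG_x$, the bounds \eqref{b2} and \eqref{al} give
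\begin{equation*}
\|\alpha F\|_2+t^{-1}\|\alpha(h_x-w_x)\|_2\lesssim\eps_1^2t^{-1/2+3\delta}.
\end{equation*}
So the terms containing $F$ or $h_x-w_x$ are of type $\mathcal R$. Also,
\begin{equation*}
|t\alpha qq_x\rho_x|+|t\alpha vq^3\ov E|\lesssim t|q|^2\big(|qE|+|\alpha E^2|\big)=\mathcal R,\qquad\alpha\ov qq^3=\mathcal R.
\end{equation*}
Finally $|\alpha v^2-v|\leq t^{-1/2}$ and $\sqrt t\,|q|^4=\mathcal R$. This proves \eqref{LTh}.

By \eqref{comm} and \eqref{Th}, $(\partial_t-P)\Pi\Theta=\Pi\LL\Theta+\mathcal R$. Let $\wt w:=w+\Pi\Theta$. Adding \eqref{weq2} and \eqref{LTh}, and using \eqref{Th} to replace $w$ by $\wt w$ on the right, we find
\begin{equation*}
\wt w_t-P\wt w=-\Pi\big[g'(u)(\wt w+\ov{\wt w})_x\big]+2\beta\Pi\big(\alpha q^3\ov{\wt w}_x\big)+\mathcal R.
\end{equation*}
We pair this with $\wt w$ and integrate by parts:
\begin{equation*}
\frac12\frac d{dt}\|\wt w\|_2^2=\int\partial_x[g'(u)]\,(\Re\wt w)^2\,dx-\beta\Re\int(\alpha q^3)_x\,\ov{\wt w}^{\,2}\,dx+\Re\langle\mathcal R,\wt w\rangle.
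\end{equation*}
Thus
\begin{equation*}
\frac d{dt}\|\wt w\|_2\lesssim\big(\|q\|_{W^{1,\infty}}^2+\eps_1^3t^{-9/8}\big)\|\wt w\|_2+\eps_1^3t^{-1+6\delta}.
\end{equation*}
Gronwall's inequality and \eqref{B1} give $\|\wt w\|_2\lesssim\eps_0t^{7\delta}$. Since $y=\wt w-\Pi\Theta+2tG$ and $t\|G\|_2\lesssim\eps_1^3t^{2\delta}$, the bound \eqref{en} follows. \qed

\section{Proof of Lemma \ref{asymp}}\label{sec5}

Throughout this section $t\in[t_0,T]$. By \eqref{en}, Lemma \ref{basic} applies with $\eps_2\approx\eps_0$. We define the profile $\gamma$ and the set of velocities $\Omega_t$ by
\begin{equation*}
\gamma:=\sqrt t\,e^{i\vartheta}q,\qquad\vartheta:=\frac{x^2}{4t},\qquad\Omega_t:=\{v\in\R:t^{-3\sigma}\leq|v|\leq t^\sigma\}.
\end{equation*}
The sets $\Omega_t$ increase with $t$. We treat in turn the regions where $q$ is negligible (Lemma \ref{ext}), the rays (Lemma \ref{rays}), the long waves at a fixed time (Lemma \ref{frontlem}), and the evolution of $A$ (Lemma \ref{coupling}).

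\begin{lem}\label{ext}
We have
\begin{gather}
|q(t,x)|\lesssim\eps_0t^{10\delta}\big(x^{-1}+(tx)^{-1/2}\big)\qquad\text{if }x>0,\label{ell}\\
|q(t,x)|+|q_x(t,x)|\lesssim\eps_0t^{-9/10}\qquad\text{if }|x|\geq t^{1+\sigma},\label{tail}\\
\|q(t)\|_{L^2(|x|\geq t^{1+\sigma}/2)}\lesssim\eps_0t^{-\sigma+\delta}.\label{tail2}
\end{gather}
\end{lem}

\begin{proof}
The functions $q$, $h_0$ and $y$ extend holomorphically to the upper half-plane, and \eqref{ode1} holds there. The first two are bounded by their $L^\infty(\R)$ norms, and $|y(x+i\eta)|\lesssim\eta^{-1/2}\|y\|_2$. We integrate the identity $(e^{iz^2/4t}q)'=\frac i{2t}e^{iz^2/4t}h$ along the vertical line above $x>0$. This gives
\begin{equation*}
|q(t,x)|\leq\frac1{2t}\int_0^\infty e^{-x\eta/2t}|h(t,x+i\eta)|\,d\eta\lesssim\frac{\|h_0\|_\infty}x+\frac{\|y\|_2}{\sqrt{tx}},
\end{equation*}
which proves \eqref{ell}.

Let $I$ be an interval of length one on which $|x|\geq t^{1+\sigma}$, and let $m:=\|q\|_{L^2(I)}$. By \eqref{Edef}, \eqref{b3} and interpolation,
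\begin{equation*}
t^\sigma m\lesssim m^{1-1/k}(\eps_0t^\delta)^{1/k}+\eps_0t^{-1+10\delta}.
\end{equation*}
Since $k\sigma=2$, this gives $m\lesssim\eps_0t^{-1+10\delta}$. Then $\|q\|_{H^2(I)}\lesssim m^{1-2/k}(\eps_0t^\delta)^{2/k}$ yields \eqref{tail}. The bound \eqref{tail2} follows from $q=(h_0+y+2itq_x)/x$.
\end{proof}

Fix $\chi\in C_c^\infty((-1,1))$ with $\chi\geq0$ and $\int\chi=1$. Let $\ell:=t^{3/4}$ and
\begin{equation*}
\Gamma(t,v):=\int\gamma(t,vt+\ell z)\chi(z)\,dz.
\end{equation*}

\begin{lem}\label{rays}
If $v\in\Omega_t$, then
\begin{equation}\label{rayode}
|\gamma(t,vt)-\Gamma(t,v)|+\Big|t\partial_t\Gamma-\frac{3i\beta}2v|\Gamma|^2\Gamma\Big|\lesssim\eps_0t^{-1/10}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} Let $I:=[vt-\ell,vt+\ell]$. We show that $\gamma$ is nearly constant on $I$. The function $\vartheta_x$ is monotone, and $|\vartheta_x|\gtrsim t^{-3\sigma}$ on $I$. Hence, for any interval $I'\subseteq I$ and any integer $j\neq0$,
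\begin{equation}\label{vdc}
\Big|\int_{I'}e^{ij\vartheta}f\,dx\Big|\lesssim t^{3\sigma}\big(\|f\|_{L^\infty(I)}+\|f_x\|_{L^1(I)}\big).
\end{equation}
By \eqref{ode1},
\begin{equation}\label{gx}
\gamma_x=\frac i{2\sqrt t}e^{i\vartheta}h=\frac i{2\sqrt t}\big(e^{i\vartheta}N+2e^{-i\vartheta}\gamma^2+e^{i\vartheta}y\big).
\end{equation}
We have $|\gamma|\leq\eps_1t^\delta$. By \eqref{ode2}, \eqref{b1} and \eqref{gx},
\begin{equation*}
\|N_x\|_{L^1(I)}+\|\gamma_x\|_{L^1(I)}\lesssim\eps_0t^{1/4+4\delta}.
\end{equation*}
We integrate \eqref{gx}, using \eqref{vdc} for the first two terms and the Cauchy--Schwarz inequality for the third. For $x,x'\in I$, this gives
\begin{equation}\label{osc}
|\gamma(t,x)-\gamma(t,x')|\lesssim\eps_0t^{-1/4+3\sigma+5\delta}+\eps_0t^{-1/8+10\delta}\lesssim\eps_0t^{-1/8+10\delta}.
\end{equation}
This bounds the first term in \eqref{rayode}.

{\bf Step 2.} We compute the derivative of $\gamma$ along rays. By \eqref{scal} and \eqref{gx},
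\begin{equation*}
(2t\partial_t+x\partial_x)\gamma=\sqrt t\,e^{i\vartheta}(y_x-N_x-2tG_x),\qquad x\gamma_x=\sqrt t\,(e^{i\vartheta})_xh.
\end{equation*}
By \eqref{Edef}, $2t(e^{i\vartheta})_xq^2=-2t(e^{i\vartheta}q^2)_x+2ie^{i\vartheta}qh$. Therefore
\begin{equation*}
2(t\partial_t+x\partial_x)\gamma=\sqrt t\,\partial_x\big[e^{i\vartheta}(y+N-2tq^2)\big]+2\sqrt t\,e^{i\vartheta}(iqh-N_x-tG_x).
\end{equation*}
By \eqref{ode2}, the resonant term $iNq$ cancels, and $iqh-N_x=2itq^3+iqy-r$. Moreover
\begin{equation*}
G_x=-\frac{3i\beta x}{2t}(q^3+\rho q)+3\beta(q^2+\rho)E+3\beta q\rho_x+\partial_xG_1.
\end{equation*}
Using Lemma \ref{basic}, we conclude that
\begin{equation}\label{rayid}
\begin{split}
2(t\partial_t+x\partial_x)\gamma={}&3i\beta\frac xt|\gamma|^2\gamma+i\Big(4+3\beta\frac xt\Big)e^{-2i\vartheta}\gamma^3\\
&+\sqrt t\,\partial_x\big[e^{i\vartheta}(y+N-2tq^2)\big]+O_{L^2}(\eps_0t^{11\delta}).
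\end{split}
\end{equation}

{\bf Step 3.} Differentiating $\Gamma$ and integrating by parts in $z$, we get
\begin{equation*}
t\partial_t\Gamma=\int\big[(t\partial_t+x\partial_x)\gamma\big](t,vt+\ell z)\,\chi(z)\,dz+\frac14\int\gamma(t,vt+\ell z)\,(z\chi)'(z)\,dz.
\end{equation*}
The last integral is controlled by \eqref{osc}, since $\int(z\chi)'=0$. It remains to average the four terms on the right of \eqref{rayid}. By \eqref{osc}, the first gives $3i\beta v|\Gamma|^2\Gamma+O(\eps_0t^{-1/8+\sigma+12\delta})$. By \eqref{vdc}, the second gives $O(\eps_0t^{-1/2+4\sigma+6\delta})$. After an integration by parts, the third gives $O(\eps_0t^{-1/4+3\delta})$. The fourth gives $O(\eps_0t^{-3/8+11\delta})$. All these errors are $O(\eps_0t^{-1/10})$.
\end{proof}

Next we solve the system \eqref{ode1}, \eqref{ode2} in the region $|x|\leq t^{1-\sigma}$, at a fixed time $t$. We use the variable $s=x/\sqrt t\in[-S,S]$, where $S:=t^{1/2-\sigma}$. We set $Q(s):=\sqrt t\,q(t,x)$ and
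\begin{equation*}
p(s):=\exp\Big(-i\int_S^sQ(s')\,ds'\Big),\qquad\varphi:=-iQp,\qquad\nu:=\tfrac12Np.
\end{equation*}
Thus $Q=i\varphi/p$ and $N=2\nu/p$.

\begin{lem}\label{frontlem}
Let $\nu_0:=iA(t)/(4\pi)$, $\varphi_0:=\nu_0\Phi$, and $p_0:=1+\nu_0(\Psi+2i\log S)$. Then, on $[-S,S]$,
\begin{equation}\label{pnu}
|p-p_0|+|\varphi-\varphi_0|\lesssim\eps_0t^{-\sigma/3},\qquad|\nu-\nu_0|\lesssim\eps_1^2t^{-\sigma/3}.
\end{equation}
\end{lem}

\begin{proof}
In the variable $s$, the identities \eqref{ode1} and \eqref{ode2} read
\begin{equation*}
Q'=-\tfrac i2sQ+iQ^2+\tfrac i2(N+y),\qquad N'=iNQ+\sqrt t\,r.
\end{equation*}
In the new unknowns they become linear:
\begin{equation}\label{lin}
p'=\varphi,\qquad\varphi'+\tfrac i2s\varphi=\nu+\tfrac12yp,\qquad\nu'=\tfrac12\sqrt t\,rp.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{en} and \eqref{b1},
\begin{equation}\label{L1}
\int_{-S}^S|y|\,ds\lesssim\eps_0t^{-\sigma/2+10\delta},\qquad\int_{-S}^S\sqrt t\,|r|\,ds\lesssim\eps_1^2t^{-\sigma/2+11\delta}.
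\end{equation}
When $y=r=0$, the general solution of \eqref{lin} is
\begin{equation*}
\nu=C_1,\qquad\varphi=C_1\Phi+C_2e^{-is^2/4},\qquad p=C_1\Psi+C_2\int_0^se^{-iz^2/4}\,dz+C_3.
\end{equation*}
So $(p_0,\varphi_0,\nu_0)$ solves the unperturbed system. By Lemma \ref{profile} (i), the propagator of this system between any two points of $[-S,S]$ has norm $O(\log t)$.

We compare the two solutions at $s=S$. By \eqref{ell}, $|Q(S)|\lesssim\eps_0t^{-1/3}$. Since $\Re N=|Q|^2$, we have $\nu(S)-\nu_0=\frac12|Q(S)|^2$. By \eqref{asy} and \eqref{b1},
\begin{equation*}
|(p-p_0)(S)|+|(\varphi-\varphi_0)(S)|\lesssim|Q(S)|+|\nu_0|/S\lesssim\eps_0t^{-1/3}.
\end{equation*}
Let $m:=\sup_{[-S,S]}|p|\geq1$. Duhamel's formula, the last equation in \eqref{lin}, and \eqref{L1} give
\begin{equation*}
|p-p_0|+|\varphi-\varphi_0|\lesssim\eps_0t^{-\sigma/2+11\delta}m\log t,\qquad|\nu-\nu_0|\lesssim\eps_1^2t^{-\sigma/2+11\delta}m.
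\end{equation*}
By \eqref{B2c}, $|p_0|\lesssim\log t$. Since $\eps_0$ is small, it follows that $m\lesssim\log t$, and \eqref{pnu} is proved.
\end{proof}

We can now identify the logarithmic correction at zero frequency. Let
\begin{equation*}
\mu(t,v):=|\gamma(t,vt)|^2=t\rho(t,vt).
\end{equation*}
Then $\int\mu\,dv=\frac12\|u_0\|_2^2$. By \eqref{Pi},
\begin{equation}\label{AA}
\mathcal A(t,v_0):=2\pi\Im N(t,v_0t)=M+2\,\mathrm{p.v.}\!\int\frac{\mu(t,v)}{v_0-v}\,dv,\qquad A(t)=\mathcal A(t,t^{-\sigma}).
\end{equation}

\begin{lem}\label{coupling}
The bounds \eqref{bconv} hold. Moreover, if $t\leq t'\leq\min(2t,T)$, then
\begin{equation}\label{mu}
\|\mu(t')-\mu(t)\|_{L^\infty(\Omega_t)}\lesssim\eps_1^2t^{-1/10+\delta},\qquad\|\mu(t')-\mu(t)\|_{L^1(\R)}\lesssim\eps_1^2t^{-2\sigma+2\delta}.
\end{equation}
\end{lem}

\begin{proof}
Since $\beta$ is real, \eqref{rayode} gives
\begin{equation}\label{mod}
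\big||\Gamma(t',v)|-|\Gamma(t,v)|\big|\lesssim\eps_0t^{-1/10}\qquad\text{for }v\in\Omega_t\text{ and all }t'\in[t,T].
\end{equation}
With \eqref{rayode} and \eqref{B1}, this proves the first bound in \eqref{mu}. For the second, we use the first bound on $\Omega_t$, the bound $\mu\lesssim\eps_1^2t^{2\delta}$ for $|v|\leq t^{-3\sigma}$, and \eqref{tail2} for $|v|\geq t^\sigma$.

Let $t\leq t'\leq\min(2t,T)$ and $v_0:=(t')^{-\sigma}$. We pass from $A(t')$ to $A(t)$ by changing first the time and then the velocity.

To change the time, we split the integral in \eqref{AA} into three parts. Where $|v-v_0|\geq v_0/2$, we use the $L^1$ bound in \eqref{mu}. The set $t^{-2}\leq|v-v_0|\leq v_0/2$ lies in $\Omega_t$, and there we use the $L^\infty$ bound. Where $|v-v_0|\leq t^{-2}$, we use $|\partial_v\mu|\lesssim\eps_1^2t^{1+2\delta}$, which follows from \eqref{B1}. The result is
\begin{equation}\label{time}
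|A(t')-\mathcal A(t,v_0)|\lesssim\eps_1^2t^{-\sigma+2\delta}.
\end{equation}

To change the velocity, we apply Lemma \ref{frontlem} at $s=v_0\sqrt t\in[S/2,S]$. Write $\tau=\tau(t)$ and $\tau'=\tau(t')$. By \eqref{asy},
\begin{equation*}
p_0(s)=1+\frac{A(t)}{2\pi}\log\frac sS+O(\eps_1S^{-2})=1-(\tau'-\tau)A(t)+O(\eps_1S^{-2}).
\end{equation*}
Since $N=2\nu/p$ and $|A|\leq2\eps_1$, we deduce from \eqref{pnu} and \eqref{B2} that
\begin{equation*}
\mathcal A(t,v_0)=\frac{A(t)}{1-(\tau'-\tau)A(t)}+O(\eps_1^2t^{-\sigma/3})=\frac{b(t)}{1-\tau'b(t)}+O(\eps_1^2t^{-\sigma/3}).
\end{equation*}
Combining this with \eqref{time}, and with \eqref{B2} at time $t'$, we get
\begin{equation*}
\frac{|b(t')-b(t)|}{(1-\tau'b(t'))(1-\tau'b(t))}\lesssim\eps_1^2t^{-\sigma/3}.
\end{equation*}
The denominator is $O(\log^2t)$, so $|b(t')-b(t)|\lesssim\eps_1^2t^{-\sigma/4}$. We sum over dyadic time intervals and use $b(t_0)=M+O(\eps_0^2)$ to obtain \eqref{bconv}.
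\end{proof}

\subsection{Proof of parts (ii)--(iv) of Proposition \ref{boot}}

{\bf Step 1.} To finish part (ii), we prove \eqref{qfront}. Let $a:=b(T)$ and $b:=b(t)$. Since $\log S=\frac12\log t-2\pi\tau$, the identities in \eqref{B2} and \eqref{B2c} give
\begin{equation*}
4\pi(1-\tau b)\,p_0=\DD_b,\qquad4\pi(1-\tau b)\,i\varphi_0=-b\Phi.
\end{equation*}
By \eqref{pnu} and \eqref{bconv}, it follows that
\begin{equation}\label{quot}
Q=\frac{-a\Phi+O(\eps_0t^{-\sigma/4}\log t)}{\DD_a+O(\eps_0t^{-\sigma/4}\log t)}.
\end{equation}
We claim that $|\DD_a|\gtrsim(\log t)^{-2}$. If $a\log t\leq2\pi$, this follows from Lemma \ref{profile} (i). Otherwise $2\pi/\log t<a\lesssim\eps_0$, and \eqref{B2} gives $s_*^2\leq\eps_0^{-1/2}\lesssim\log t$. The claim then follows from \eqref{Qbd}. Hence \eqref{quot} gives
\begin{equation*}
|Q-Q_a|\lesssim\eps_0t^{-\sigma/4}\log^5t\lesssim\eps_0t^{-p_1}.
\end{equation*}

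{\bf Step 2.} For part (iii), we first show that
\begin{equation}\label{sharp}
\langle v\rangle\big(|\gamma(t,vt)|+|\Gamma(t,v)|\big)\lesssim\eps_0\qquad\text{if }t^{-\sigma}\leq|v|\leq t^\sigma.
\end{equation}
Let $t_v:=\max(t_0,|v|^{1/\sigma},|v|^{-1/\sigma})\leq t$. Then $v\in\Omega_{t_v}$ and $\langle v\rangle\lesssim t_v^\sigma$. By \eqref{rayode} and \eqref{mod}, it suffices to prove that $\langle v\rangle|\gamma(t_v,vt_v)|\lesssim\eps_0$. If $t_v=t_0$, this follows from \eqref{en}. If $|v|=t_v^\sigma$, it follows from \eqref{tail}. If $|v|=t_v^{-\sigma}$, it follows from \eqref{qfront}, because \eqref{ReD} and \eqref{B2c} give
\begin{equation*}
\Re\DD_a(t_v,v\sqrt{t_v})=4\pi-2\sigma a\log t_v+O(|a|)\geq\pi.
\end{equation*}
This proves \eqref{sharp}. By \eqref{Edef} and \eqref{b3}, $|q_x|\lesssim|x/t||q|+\eps_0t^{-1/2}$ for $|x|\leq t^{1+\sigma}$. Together with \eqref{sharp} and \eqref{tail}, this proves part (iii).

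{\bf Step 3.} Assume finally that the hypotheses hold for every $T$. By \eqref{mod}, for each $v\neq0$ the function $|\Gamma(t,v)|$ has a limit $\omega(v)$, and $\big||\Gamma|-\omega\big|\lesssim\eps_0t^{-1/10}$ on $\Omega_t$. If $t^{-\sigma}\leq|v|\leq t^\sigma$, then \eqref{rayode} and \eqref{sharp} give
\begin{equation*}
\Big|t\partial_t\Big[\Gamma(t,v)\exp\Big(-\frac{3i\beta}2v\,\omega(v)^2\log t\Big)\Big]\Big|\lesssim\eps_0t^{-1/10}.
\end{equation*}
So the expression in square brackets converges, at the rate $\eps_0t^{-1/10}$, to a limit $W(v)$ with $|W|=\omega$. By \eqref{sharp}, $\langle v\rangle|W|\lesssim\eps_0$. By \eqref{ell}, $W(v)=0$ for $v>0$. This proves \eqref{modscat} for $t^{-\sigma}\leq|x/t|\leq t^\sigma$. For $|x/t|\geq t^\sigma$, both $u$ and the main term in \eqref{modscat} are $O(\eps_0t^{-1/2-\sigma})$.

Summing \eqref{mu} over dyadic times, we see that both bounds there remain true with $|W|^2$ in place of $\mu(t')$. In particular $\mu(t)\to|W|^2$ in $L^1$, which gives the first identity in \eqref{trace}. The splitting used for \eqref{time} shows that
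\begin{equation*}
A(t)=M+2\int_{-\infty}^0\frac{|W(v)|^2}{t^{-\sigma}-v}\,dv+O(\eps_1^2t^{-\sigma+2\delta}).
\end{equation*}
By \eqref{bconv} and \eqref{B2}, $b(t)$ converges to a nonpositive limit. Since $\tau\to\infty$, it follows that $A=b/(1-\tau b)\to0$. Monotone convergence now gives the second identity in \eqref{trace}. This completes the proof of Lemma \ref{asymp}. \qed

\end{document}
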